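\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathsf{E}}
\renewcommand{\P}{\mathsf{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Bes}{\mathcal{B}}
\newcommand{\sL}{\mathsf{L}}
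\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Strong well-posedness of the stochastic heat equation with drift in $H^{-2}$ and the exact Besov range}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the equation
$$
\partial_tu_t(x)=\frac12\partial^2_{xx}u_t(x)+b(u_t(x))+\dot W_t(x),\qquad t>0,\ x\in[0,1],
$$
where $\dot W$ is a space-time white noise and $b$ is a distribution. We prove that if $b$ belongs to the uniformly local Sobolev space $H^{-2}_{\ul}(\R)$, then the solutions with regularized drifts converge in probability, with no renormalization, to a limit which does not depend on the regularization. We deduce that the equation is well-posed in this sense on the Besov space $\Bes^\beta_{q,\infty}(\R)$ if and only if $\beta>-2$ and $\beta-1/q>-5/2$. The result covers $b=\delta_0'$ and all homogeneous distributions of degree in $(-5/2,0]$. Athreya, Butkovsky, L\^e and Mytnik obtained strong solutions for $\beta-1/q\ge-1$, $\beta>-1$, and weak solutions for $\beta-1/q>-3/2$. The proof combines reversibility with the comparison principle to show that the solution is stable under a small resampling of the noise.
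\end{abstract}

\tableofcontents

\section{Introduction}

Space-time white noise makes it possible to solve reaction--diffusion equations whose reaction term is not a function. The purpose of this article is to determine how far this effect goes on the two-parameter scale of Besov spaces $\Bes^\beta_q=\Bes^\beta_{q,\infty}(\R)$. The equation is
\begin{equation}\label{SPDE}
\partial_tu_t(x)=\frac12\partial^2_{xx}u_t(x)+b(u_t(x))+\dot W_t(x),\qquad t\in(0,T],\ x\in D,
\end{equation}
where $D=[0,1]$ carries periodic or Neumann boundary conditions, and the initial condition $u_0$ is H\"older continuous of every order below $1/2$. We show that the solution, as a function of the noise, extends continuously from smooth drifts to all drifts which are uniformly locally in $H^{-2}(\R)$, see Theorem~\ref{T:main}. On $\Bes^\beta_q$ such an extension exists exactly when
\begin{equation}\label{range}
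\beta>-2\quad\text{and}\quad\beta-\frac1q>-\frac52,
\end{equation}
see Theorem~\ref{T:range}. For periodic drifts we also characterize the stationary solution without reference to approximations and prove its pathwise uniqueness, see Theorem~\ref{T:mart}.

\medskip
The study of \eqref{SPDE} with irregular $b$ goes back to Gy\"ongy and Pardoux \cite{GP}, who treated bounded and suitably integrable functions. Bounebache and Zambotti \cite{BZ} used Dirichlet forms to construct weak solutions when $b$ is a finite measure; see \cite{GW,LLZ} for later work on such gradient systems. Athreya, Butkovsky, L\^e and Mytnik \cite[Theorem~2.6]{ABLM} applied stochastic sewing \cite{Le} and proved strong existence and uniqueness for $\beta-1/q\ge-1$, $\beta>-1$, and weak existence for $\beta-1/q>-3/2$. Butkovsky and Mytnik \cite{BM} then proved uniqueness in law for $b\in\Bes^\alpha_\infty$, $\alpha>-3/2$. Dareiotis, Holland and L\^e \cite{DHL} obtained strong solutions for $\alpha>-1$ with multiplicative noise.

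The thresholds in \cite{ABLM,BM,DHL} are expressed through the H\"older index $\beta-1/q$. Condition \eqref{range} shows that this index does not decide the question: some spaces with index close to $-5/2$ are admissible, while $\Bes^{-2}_\infty$ is not. What matters is square integrability. If $b=h''$, then \eqref{SPDE} is formally reversible for the Wiener measure weighted by $\exp(2\int_Dh'(f(x))\,dx)$. As observed by Bouleau and Yor \cite{BY}, It\^o's formula gives a meaning to such integrals for non-smooth $h$, and all it needs is that $h$ be locally in $L_2$. Our results say that the dynamics needs nothing more, even for strong solutions.

To reach this class we cannot treat the drift as a perturbation of the Gaussian solution, and we cannot estimate it by its worst local size. We obtain a priori bounds from reversibility, transfer them to fixed initial conditions by monotonicity, and keep track of how much of the $L_2$ norm of $h$ the solution sees in each small space-time box.

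We point out what is not claimed. The article \cite{ABLM} also covers $D=\R$ and bounded measurable $u_0$, and we do not treat these cases. For $\beta-1/q\le-3/2$ we do not claim that our solution satisfies \cite[Definition~2.3]{ABLM}. Finally, the necessity of \eqref{range} concerns arbitrary approximations of the drift. It does not exclude the convergence of special or renormalized approximations.

Section~\ref{S:2} contains the results and an outline of the method. In Section~\ref{S:3} we derive the theorems from three key propositions. These are proved in Section~\ref{S:5}, on the basis of the regularity lemmas of Section~\ref{S:4}. The appendix contains estimates for Brownian motion.

\medskip
\noindent\textbf{Convention on constants.} The letters $C$ and $c$ in estimates stand for positive constants which may differ between occurrences. They may depend on the parameters $\sL$, $R$, $\eps$ introduced in Section~\ref{S:3}, but they do not depend on the drift in any other way. Further dependence is shown by subscripts.

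\section{Main results}\label{S:2}

\subsection{Well-posedness for drifts in \texorpdfstring{$H^{-2}$}{H(-2)}}

In the periodic case we regard $D$ as a circle, and intervals are arcs. We write $|x-y|$ for the distance in $D$, $B(y,d)$ for closed balls, and $\la\cdot,\cdot\ra$ for the scalar product in $L_2(D)$. Let $\C^{1/2-}$ be the set of functions on $D$ which are H\"older continuous of every order below $1/2$. Let $\C_b^\infty$ be the set of functions on $\R$ which are bounded together with all their derivatives.

Fix $\psi_0\in\C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. The space $H^{-2}_{\ul}$ consists of the distributions $b$ such that
$$
\|b\|_{H^{-2}_{\ul}}:=\sup_{a\in\R}\|\psi_0(\cdot-a)b\|_{H^{-2}(\R)}<\infty .
$$

\begin{definition}
A sequence $(b_n)$ \emph{converges boundedly} to $b$ if $\sup_n\|b_n\|_{H^{-2}_{\ul}}<\infty$ and $\psi b_n\to\psi b$ in $H^{-2}(\R)$ for every $\psi\in\C_c^\infty(\R)$.
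\end{definition}

The mollifications of any $b\in H^{-2}_{\ul}$ belong to $\C_b^\infty$ and converge boundedly to $b$. The following terminology is adapted from \cite{GP}.

\begin{definition}
A continuous random field $u$ is the \emph{constructable solution} of \eqref{SPDE} if, for every sequence $(b_n)\subset\C_b^\infty$ converging boundedly to $b$, the solutions $u^n$ with drift $b_n$, initial condition $u_0$ and noise $W$ satisfy
$$
\sup_{t\in[0,T]}\sup_{x\in D}|u^n_t(x)-u_t(x)|\to0\quad\text{in probability}.
$$
\end{definition}

Such a solution is unique. It is also strong, that is, adapted to the filtration of $W$.

\begin{theorem}\label{T:main}
For every $b\in H^{-2}_{\ul}$, $u_0\in\C^{1/2-}$ and $T>0$, equation \eqref{SPDE} has a constructable solution. If a sequence of drifts in $H^{-2}_{\ul}$ converges boundedly to $b$, then the constructable solutions converge to the one with drift $b$, uniformly on $[0,T]\times D$, in probability.
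\end{theorem}

As in \cite{ABLM}, we say that $b_n\to b$ in $\Bes_q^{\beta-}$ if $(b_n)$ is bounded in $\Bes_q^\beta$ and converges to $b$ in $\Bes_q^{\beta'}$ for all $\beta'<\beta$.

\begin{theorem}\label{T:range}
Let $\beta\in\R$, $q\in[1,\infty]$ and $T>0$. The following are equivalent.
\begin{enumerate}
\item[\rm(a)] $\beta>-2$ and $\beta-1/q>-5/2$.
\item[\rm(b)] For every $u_0\in\C^{1/2-}$ and every sequence $(b_n)\subset\C_b^\infty$ converging in $\Bes_q^{\beta-}$, the solutions $u^n$ converge in probability in $\C([0,T]\times D)$.
\item[\rm(c)] Statement {\rm(b)} holds with convergence in law in place of convergence in probability.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:ex}
Equation \eqref{SPDE} has a constructable solution if $b$ is the derivative of a finite signed measure, for instance any multiple of $\delta_0'$. The same is true if $b$ is a homogeneous distribution of degree in $(-5/2,0]$.
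\end{corollary}

\begin{remark}
Let $b\in\Bes^\alpha_\infty$, $\alpha\in(-3/2,0)$. By \cite[Proposition~3.4]{ABLM}, a limit in probability of the solutions with mollified drifts is a solution in the sense of that article and lies in the class $\mathcal V(5/8)$ defined there. By \cite[Theorem~2.6]{BM}, all solutions in this class have the same law. Since the equation expresses the noise as a measurable function of the solution, they all coincide with the constructable solution. So the two notions agree in this range.
\end{remark}

Our last result describes the limit intrinsically. Let $b=h''$, where $h$ is locally square integrable and has period $\sL\ge1$. As we will see, every drift in $H^{-2}_{\ul}$ is of this form on any bounded interval.

Let $\nu$ be the $\sigma$-finite measure on $\C(D)$ under which $f(0)$ has Lebesgue distribution and $f-f(0)$ is an independent Brownian bridge (periodic case) or Brownian motion (Neumann case). It induces a probability measure $\mu_0$ on $\C(D)/\sL\Z$, the space of paths modulo vertical shifts by $\sL$. Put
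\begin{equation}\label{gibbs}
\U_h(f):=\int_Dh'(f(x))\,dx,\qquad\rho:=\frac{e^{2\U_h}}{\int e^{2\U_h}\,d\mu_0},\qquad\mu:=\rho\mu_0 .
\end{equation}
For non-smooth $h$, the variable $\U_h$ is defined by continuity, see \eqref{rho} below.

A \emph{cylinder function} is a smooth function, bounded with all its derivatives, of finitely many coordinates of $f$ in the eigenbasis of the Laplacian, which is $\sL$-periodic in $\la f,1\ra$. We denote by $\nabla$ the gradient in $L_2(D)$. The form $\frac12\int|\nabla\Phi|^2d\mu$ on cylinder functions is closable in $L_2(\mu)$. Indeed, by \eqref{rho} this space embeds into $L_{3/2}(\mu_0)$, where $\nabla$ is closable. Let $\cL$ be the generator of the closure and let $\cP_t:=e^{t\cL}$.

\begin{definition}
Let $W$ be an $(\F_t)$-white noise on a filtered probability space. A continuous adapted field $v$ is a \emph{stationary martingale solution} if each $v_t$ has law $\mu$ modulo $\sL$ and
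\begin{equation}\label{ito}
\Phi(v_t)=\Phi(v_0)+\int_0^t\cL\Phi(v_s)\,ds+\int_0^t\la\nabla\Phi(v_s),dW_s\ra\quad\text{a.s.}
\end{equation}
for every $t$ and every $\Phi$ in the domain of $\cL$.
\end{definition}

\begin{theorem}\label{T:mart}
The constructable solution whose initial condition is independent of $W$ and has law $\mu$ modulo $\sL$ is a stationary martingale solution. Every stationary martingale solution coincides with the constructable solution with the same initial condition and noise.
\end{theorem}

\subsection{Overview of the proofs of the main results}

All estimates are proved for smooth periodic $h$, with constants depending only on the period and the $L_2$ norm. Let $K$ be the contribution of the drift to the mild formulation. In a box of width $r$ and duration $r^2$ the noise contributes $r^{1/2}$. In this outline we ignore factors $r^{-\eps}$.

\emph{Step 1.} In equilibrium, the forward--backward martingale decomposition of Lyons and Zheng \cite{LZ}, applied with a suitable weight, gives $|K|\lesssim r^{1/2}\eta$. Here $\eta$ is $r^{1/4}$ times the $L_2$ norm of $h$ over the heights visited by the solution in the box. The supremum of $\eta$ is at most of order $r^{1/4}$, but its quadratic mean is at most of order $r^{1/2}$.

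\emph{Step 2.} By comparison, a cruder bound on $K$ holds for fixed initial conditions. A reflection argument turns it into a Lipschitz bound for the \emph{mean} of the solution as a function of the initial condition. This allows us to couple the solution with an equilibrium one, by a generalized coupling in the spirit of \cite{KS,BM}. We recover the bound $r^{1/2}\eta$ and find that $\E K$ has Lipschitz constant $\eta$.

\emph{Step 3.} We compare two stationary solutions whose noises differ by $\delta$. We expand the difference of their drifts into the dyadic martingale differences used in stochastic sewing \cite{Le}. Distant boxes are almost independent, so the errors add in mean square in space as well as in time. Hence only the quadratic mean of $\eta$ enters. This shows that the solutions remain close, that is, the solution is noise stable in the sense of \cite{BKS}.

\emph{Step 4.} The Dirichlet forms converge in the sense of \cite{KuSh}, a method used for measure-valued drifts in \cite{BZ}. By the Veretennikov--Krylov formula \cite{VK}, each Wiener chaos component of the solution converges. Noise stability makes the tail of the expansion uniformly small. For other uses of chaos expansions in the study of strong solutions, see \cite{LJR,Kr}.

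\section{Proofs of the main results}\label{S:3}

For a function $g$ on $\R$ define $g^\sharp$ on $D$ by $g^\sharp(x)=\sum_{n\in\Z}g(x+n)$ in the periodic case and $g^\sharp(x)=\sum_{n\in\Z}(g(2n+x)+g(2n-x))$ in the Neumann case. If $g_t$ is the centered Gaussian density with variance $t$, then $p_t(x,y)=g_t(\cdot-y)^\sharp(x)$ is the kernel of the heat semigroup $P_t$ on $D$.

Throughout, $\eps>0$ is an arbitrary number below a sufficiently small absolute constant, and $[f]$ is the H\"older seminorm of order $1/2-\eps$. Thus $[P_tf]\le[f]$, and $[P_tf]\le Ct^{-1/4}\|f\|_\infty$ for $t\le1$. We write $\|\cdot\|_m$ for the norm in $L_m(\Omega)$, $m<\infty$.

\begin{assumption}\label{A}
We have $b=h''$, where $h$ is smooth, has period $\sL\ge1$, and $\|h\|_{L_2(0,\sL)}\le R$.
\end{assumption}

This assumption is in force in all propositions and lemmas of Sections~\ref{S:3}--\ref{S:5}. We denote by $u^f$ the solution started from $f$, and write
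$$
u_t=P_{t-s}u_s+V_{s,t}+K_{s,t},\qquad V_{s,t}:=\int_s^tP_{t-\tau}\,dW_\tau,\qquad K_{s,t}:=\int_s^tP_{t-\tau}b(u_\tau)\,d\tau,
$$
with $V_t:=V_{0,t}$ and $K_t:=K_{0,t}$. We use three classical facts about equations with smooth drift, see \cite{Fu,DZ}.

\begin{enumerate}
\item[(F1)] \emph{Comparison.} Let $O$ be $D$ or an interval, with boundary $\partial O$ relative to $D$. Suppose that the noises of two solutions agree on $[s,t]\times O$. If the solutions are ordered on $\{s\}\times O$ and on $[s,t]\times\partial O$, then they are ordered on $[s,t]\times O$. This is the maximum principle for their difference, and it also applies to ordered Lipschitz drifts. Note that $u^{f+\sL}=u^f+\sL$.
\item[(F2)] \emph{Linearization.} The derivatives of $u$ with respect to the initial condition and the forcing are given by the fundamental solution $J(s,y;t,x)$ of $\partial_t-\frac12\partial_{xx}^2-b'(u)$. It is continuous for $s<t$, and $0\le J\le e^{(t-s)\|b'\|_\infty}p_{t-s}(x,y)$.
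\item[(F3)] \emph{Reversibility.} The measure $e^{2\U_h}\nu$ is reversible; this holds for every $h\in\C_b^\infty$. Modulo $\sL$, the transition semigroup is $\cP_t$, and \eqref{ito} holds. We call a solution \emph{stationary} if $u_0$ is independent of $W$ and has law $\mu$ modulo $\sL$.
\end{enumerate}

On an interval of length at most $1/2$, the measure $\mu_0$ is dominated by $\sqrt2$ times the law of a Brownian motion $X$ with uniform starting point. Lemma~\ref{L:BM} therefore gives, for every $m<\infty$,
\begin{equation}\label{rho}
\|\U_h\|_{L_m(\mu_0)}\le C_m\|h\|_{L_2(0,\sL)},\qquad\|\rho\|_{L_m(\mu_0)}+\|\rho^{-1}\|_{L_m(\mu_0)}\le C_m .
\end{equation}
By the Cauchy--Schwarz inequality and Fernique's theorem, $\mu([f]>M)\le Ce^{-cM^2}$. Also, if $G$ depends only on the restriction of the path to such an interval, then
\begin{equation}\label{transfer}
\|G\|_{L_m(\mu)}\le C\|G(X)\|_{2m}.
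\end{equation}

We now state the key propositions. They are proved in Section~\ref{S:5}. For $u=u^f$ put
$$
Q^f_t(x,y):=\E J(0,y;t,x)\ge0 .
$$
This is the kernel of the derivative of the map $f\mapsto\E u^f_t(x)$.

\begin{proposition}[Mean response]\label{P:Q}
With $k=301$, for all $t>0$, $x,y\in D$ and $f$,
$$
Q_t^f(x,y)\le C(1+[f])^k(t^{-1/2}+t^{1/2}).
$$
\end{proposition}

\begin{proposition}[Tightness]\label{P:tight}
Let $u_0$ be a fixed element of $\C^{1/2-}$, or let it have law $\mu_0$ with $u_0(0)\in[0,\sL)$. Then the laws of $u$, for all $h$ as in Assumption~\ref{A}, form a tight family on $\C([0,T]\times D)$.
\end{proposition}

\begin{proposition}[Noise stability]\label{P:noise}
Let $\widetilde W$ be an independent copy of $W$ and let $\delta\in(0,1)$. Let $u$ and $v$ be stationary solutions with $u_0=v_0$ independent of $(W,\widetilde W)$, driven by $W$ and by $W':=\sqrt{1-\delta^2}\,W+\delta\widetilde W$. Then for every $t>0$,
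$$
\sup_{x\in D}\E|u_t(x)-v_t(x)|\le C_t\delta^{1/3}.
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:main}]
In Steps 1--4 we let $b_n=h_n''$, where the $h_n$ are smooth, $\sL$-periodic and converge to $h$ in $L_2(0,\sL)$. Objects attached to $h_n$ carry the index $n$. By \eqref{rho}, $\rho_n^{\pm1}\to\rho^{\pm1}$ in every $L_m(\mu_0)$.

\emph{Step 1. Resolvents.} Put $\cR:=(1-\cL)^{-1}$. Fix a cylinder function $\Phi$ and let $U_n:=\cR_n\Phi=\int_0^\infty e^{-t}\cP_t^n\Phi\,dt$. Since $J\ge0$, we have $|\nabla\cP_t^n\Phi(f)(y)|\le C_\Phi\int Q_t^f(x,y)\,dx$. By Proposition~\ref{P:Q}, $U_n$ and $\nabla U_n$ are bounded in every $L_m(\mu_0)$. Testing the equations for $U_n$ and $U_l$ against $\Psi=U_n-U_l$, we get
$$
\int\Bigl(\Psi^2+\frac12|\nabla\Psi|^2\Bigr)\rho_n\,d\mu_0=\int\Bigl((\Phi-U_l)\Psi-\frac12\la\nabla U_l,\nabla\Psi\ra\Bigr)(\rho_n-\rho_l)\,d\mu_0\to0
$$
as $n,l\to\infty$. Hence $(U_n)$ converges in every Gaussian Sobolev space $W^{1,m}(\mu_0)$. Cylinder functions are dense in $W^{1,4}(\mu_0)$, so this space is contained in the domain of the limiting form. Passing to the limit in the equation for $U_n$, we find that the limit is $\cR\Phi$.

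Identify $L_2(\mu_n)$ and $L_2(\mu)$ with $L_2(\mu_0)$ through multiplication by $\sqrt{\rho_n}$ and $\sqrt\rho$. The operators $\cR_n$ and $\nabla\cR_n$ are uniformly bounded, so they converge strongly to $\cR$ and $\nabla\cR$. We have $\cP_t^n=\cR_n\theta_t(\cR_n)$, where $\theta_t(\lambda)=\lambda^{-1}e^{t(1-1/\lambda)}$ is continuous on $[0,1]$. Therefore $\cP_t^n\to\cP_t$ and $\nabla\cP_t^n\to\nabla\cP_t$ strongly for each $t>0$. By the energy identity, the maps
\begin{equation}\label{isom}
\Phi\mapsto\bigl(\cP_t^n\Phi,\ (\nabla\cP^n_{t-s}\Phi)_{s\in(0,t)}\bigr)
\end{equation}
and their analogue for $\cP$ are isometries, where the second component has the $L_2(ds)$ norm. Pointwise convergence in $s$ and convergence of norms imply that these maps converge strongly.

\emph{Step 2. Chaos expansion.} Every stationary martingale solution satisfies
\begin{equation}\label{mildito}
\Phi(v_t)=\cP_t\Phi(v_0)+\int_0^t\la\nabla\cP_{t-s}\Phi(v_s),dW_s\ra,\qquad\Phi\in L_2(\mu).
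\end{equation}
For $\Phi$ in the domain of $\cL$ this follows by applying \eqref{ito} to $\cP_{t-s_i}\Phi$ on the intervals $[s_i,s_{i+1}]$ of a partition and refining the partition. It extends to $L_2(\mu)$ by isometry. Iterating \eqref{mildito}, we see that given $v_0$, the component of $\Phi(v_t)$ in the $j$th Wiener chaos is the iterated integral with kernel
\begin{equation}\label{kernel}
\cP_{s_1}\nabla\cP_{s_2-s_1}\cdots\nabla\cP_{t-s_j}\Phi(v_0),\qquad0<s_1<\dots<s_j<t .
\end{equation}

Let $u_0$ have law $\mu_0$ and let $\Phi$ be a cylinder function. The kernels \eqref{kernel} for $u^n$ are obtained by composing the maps \eqref{isom}. By Step 1, induction and dominated convergence, each chaos component of $\sqrt{\rho_n(u_0)}\,\Phi(u^n_t)$ converges in $L_2(\Omega)$. Let $e_{n,j}$ be the squared norm of the $j$th component. Since $\Phi$ is bounded and Lipschitz on $L_1(D)$, Proposition~\ref{P:noise} gives
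$$
2\sum_{j\ge0}\bigl(1-(1-\delta^2)^{j/2}\bigr)e_{n,j}\le C_{t,\Phi}\,\delta^{1/3}.
$$
Indeed, the left-hand side is $\E|\Phi(u_t)-\Phi(v_t)|^2$ in the notation of that proposition. With $\delta=l^{-1/2}$ we obtain $\sum_{j\ge l}e_{n,j}\le C_{t,\Phi}\,l^{-1/6}$. As $u^n$ is a strong solution, $\Phi(u^n_t)$ is the sum of its chaos components. Hence it converges in probability.

\emph{Step 3. Random initial conditions.} By Proposition~\ref{P:tight}, the pairs $(u^n,u^l)$ are tight. By Step 2, any limit point $(u,u')$ as $n,l\to\infty$ satisfies $\Phi(u_t)=\Phi(u'_t)$ a.s. for all $t$ and all cylinder functions. So $u_t-u'_t\in\sL\Z$, and $u=u'$ by continuity. Thus $(u^n)$ converges in probability in $\C([0,T]\times D)$. By periodicity, the same holds for every initial law which is absolutely continuous with respect to $\nu$.

\emph{Step 4. Fixed initial conditions.} Let $u_0\in\C^{1/2-}$ and $\gamma>0$. The function $u_0$ can be approximated by smooth functions in $\C^{1/2-\eps}$. Hence the set of $f$ with $\|f-u_0\|_\infty\le\gamma$ and $[f]\le[u_0]+1$ has positive and finite $\nu$-measure. Sample $f$ from the normalized restriction of $\nu$ to this set, and let $u^{n,\pm}$ start from $f\pm\gamma$. Then $u^{n,-}\le u^n\le u^{n,+}$, and both bounds converge in probability. By Proposition~\ref{P:Q},
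$$
\E\bigl(u_t^{n,+}(x)-u_t^{n,-}(x)\bigr)\le C_{t,u_0}\gamma .
$$
Since $\gamma$ is arbitrary, $u^n_t(x)$ is Cauchy in probability. Proposition~\ref{P:tight} upgrades this to convergence in $\C([0,T]\times D)$.

\emph{Step 5. General drifts.} Let $M\ge1$ and let $\psi\in\C_c^\infty(-M-1,M+1)$ be equal to $1$ on $[-M,M]$. To $b$ we associate the $(2M+2)$-periodic extension $h$ of $\psi\cdot(\frac12|\cdot|*(\psi b))$. Then $h''=b$ on $(-M,M)$. The map $b\mapsto h$ is linear, preserves smoothness, and $\|h\|_{L_2(0,2M+2)}\le C_M\|\psi b\|_{H^{-2}}$.

Let $b_n\in\C_b^\infty$ converge boundedly to $b$. Until it leaves $(-M,M)$, $u^n$ agrees with a solution to which Step 4 applies. It remains to show that
\begin{equation}\label{noexpl}
\lim_{M\to\infty}\sup_n\P\Bigl(\sup_{t\le T}\|u_t^n\|_\infty\ge M\Bigr)=0 .
\end{equation}
Apply the above construction with $M=2$ to the translates of $b_n$, and use Proposition~\ref{P:tight}. We find $t_0>0$ such that, for all $n$ and $a$, the solution started from the constant $a$ stays in $(a-1,a+1)$ up to time $t_0$ with probability at least $1/2$. Let $j\ge\|u_0\|_\infty$. By comparison and the strong Markov property, once $\max_xu^n_t(x)$ has reached $j$, it needs time at least $t_0$ to reach $j+1$ with conditional probability at least $1/2$. The same holds for the minimum, and \eqref{noexpl} follows.

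Interlacing two sequences shows that the limit does not depend on $(b_n)$. The second assertion follows by replacing each drift in the sequence by a sufficiently fine mollification.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:mart}]
We keep the notation of Step 1 above and let $u_0$ have law $\mu$. The invariance of $\mu_n$ passes to the limit, so $u_t$ has law $\mu$. By \eqref{rho} and stationarity, $\|G(u^n_s)\|_2\le C\|G\|_{L_8(\mu_0)}$ for every $G$. Approximating by bounded continuous functions, we see that $G_n(u_s^n)\to G(u_s)$ in $L_2(\Omega)$ whenever $G_n\to G$ in $L_8(\mu_0)$. We may therefore pass to the limit in \eqref{ito} for $U_n$, using $\cL_nU_n=U_n-\Phi$. This gives \eqref{ito} for the functions $\cR\Phi$, which form a core of $\cL$.

Let $v$ be any stationary martingale solution and let $u$ be the constructable solution with $u_0=v_0$. By \eqref{kernel}, $\E[\Phi(v_t)\,|\,v_0,W]=\Phi(u_t)$. Since $\Phi(v_t)$ and $\Phi(u_t)$ have the same $L_2$ norm, they are equal. As in Step 3, $v=u$.
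\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:range}]
Assume (a) and choose $\beta'<\beta$ which also satisfies (a). The operator $(1-\partial^2)^{-1}$ maps $\Bes_q^{\beta'}$ into $\Bes_q^{\beta'+2}$, which embeds into $L_{q\vee2}(\R)$. Hence $\Bes_q^{\beta'}$ embeds into $H^{-2}_{\ul}$, and Theorem~\ref{T:main} gives (b). Clearly (b) implies (c).

Suppose that (a) fails. Fix a nonzero $\psi\in\C_c^\infty(-1,1)$. If $\beta\le-2$, put $H_n(a):=n^{-1}\psi(a)\sin(na)$ and $\sigma_0:=1$. Otherwise put $H_n(a):=n^{-1/2}\psi(na)$ and $\sigma_0:=1/2+1/q$. In both cases $\beta+3\le\sigma_0<2$, and $\|H_n^{(j)}\|_{L_q}\le Cn^{j-\sigma_0}$ for $j=0,1,2$. By interpolation, $\|H_n\|_{\Bes_q^\sigma}\le C_\sigma n^{\sigma-\sigma_0}$ for $\sigma\in(0,2)$. Thus $b_n:=H_n'''\to0$ in $\Bes_q^{\beta-}$. The $L_2$ norms of $h_n:=H_n'$ are bounded away from $0$ and $\infty$, while $\|H_n\|_{L_2}\to0$. Hence
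\begin{equation}\label{highfreq}
\liminf_{n\to\infty}\int_{|\lambda|\ge1}|\widehat h_n(\lambda)|^2\,d\lambda>0 .
\end{equation}

Suppose that (c) holds. Interlacing $(b_n)$ with the zero sequence, we see that for every $u_0\in\C^{1/2-}$ the solutions $u^n$ converge in law to the solution of the linear equation. Write $\U_n=\U_{h_n}$. Let $\mathcal A$ be the set of paths which meet $[-1,1]$. Then $\nu(\mathcal A)<\infty$ and $\U_n=0$ outside $\mathcal A$. Given $f(0)=a$, the probability of $\mathcal A$ has Gaussian decay in $a$. So by Lemma~\ref{L:BM}, the functions $e^{|\U_n|}$ are bounded in every $L_m(\mathcal A,\nu)$. Along a subsequence, $e^{2\U_n}$ converges weakly in $L_2(\mathcal A,\nu)$ to some $\bar\rho$. We put $\bar\rho=1$ outside $\mathcal A$.

Let $\Phi,\Psi$ be bounded continuous functions on $\C(D)$ with bounded supports. By (F3), the expression $\int\Phi(f)\,\E\Psi(u_T^{n,f})\,e^{2\U_n(f)}\,\nu(df)$ is symmetric in $\Phi$ and $\Psi$. The expectations converge pointwise and are bounded, so we may pass to the limit. Denote by $\pi(f,df')$ the transition kernel of the linear equation at time $T$. We obtain that $\bar\rho(f)\nu(df)\pi(f,df')$ is symmetric. The measure $\nu(df)\pi(f,df')$ is symmetric too, and it is equivalent to $\nu\otimes\nu$ by the Feldman--H\'ajek theorem. Hence $\bar\rho$ is constant, that is, $\bar\rho=1$.

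Since $\int\U_n\,d\nu=\int_\R h_n'=0$, we get $\int(e^{2\U_n}-1-2\U_n)\,d\nu\to0$. So $\U_n\to0$ in measure, and then in $L_2(\nu)$. On the other hand, $f(x)-f(y)$ is Gaussian with variance at most $|x-y|$, and Plancherel's identity gives
$$
\int\U_n^2\,d\nu\ge c\int_\R\lambda^2|\widehat h_n(\lambda)|^2\int_{D^2}e^{-\lambda^2|x-y|/2}\,dx\,dy\,d\lambda\ge c\int_{|\lambda|\ge1}|\widehat h_n(\lambda)|^2\,d\lambda .
$$
This contradicts \eqref{highfreq}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ex}]
The derivative of a finite measure has Fourier transform $O(|\lambda|)$, so it lies in $H^{-2}$. Let $b$ be homogeneous of degree $-\sigma$, $0\le\sigma<5/2$. Then $\widehat b$ is homogeneous of degree $\sigma-1$, so the high-frequency part of $b$ lies in $H^{-2}$. The low-frequency part is bounded, because $b$ is bounded away from the origin.
\end{proof}

\section{Regularity lemmas}\label{S:4}

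From now on $r$ denotes a spatial scale, which is always smaller than some $r_0(\sL,R,\eps)$. We put
$$
N:=r^{-\eps},\qquad\kappa:=\frac1{200},\qquad\M(a,\lambda):=\int_{a-\lambda}^{a+\lambda}(1+h(z)^2)\,dz .
$$
When a lemma is used at another scale $\ell$, the number $N$ in it is replaced by $\ell^{-\eps}$. The symbol $O(r^\infty)$ denotes a quantity bounded by $C_nr^n$ for every $n$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(r^\infty)$. For example, w.o.p. $\|V_t\|_\infty\le Nr^{1/2}/2$ and $[V_t]\le N/2$ for all $t\le r^2$. We will often use that $\|Y\|_m\le a$ implies $\P(|Y|>ea)\le e^{-m}$.

\subsection{Estimates in equilibrium}

\begin{lemma}\label{L:stat}
Let $u$ be stationary, $2\le m\le r^{-1/5}$, $0\le t-s\le r^2$ and $x,y\in D$.
\begin{enumerate}
\item[\rm(i)] $\|K_{s,t}(x)\|_m\le Cm^2(t-s)^{3/8}$ and $\|u_t(x)-u_s(y)\|_m\le Cm^2(|t-s|^{1/4}+|x-y|^{1/2})$.
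\item[\rm(ii)] If $m\ge|\log r|$, then $\bigl\|\sup_{\tau\le r^2}\|K_\tau\|_\infty\bigr\|_m\le Cm^2r^{3/4}$.
\item[\rm(iii)] Let $a\in\R$, $\lambda>0$, and let $\mathcal G$ be the event that $u\in[a-\lambda,a+\lambda]+\sL\Z$ on $[s,t]\times B(x,Nr)$. Then
$$
\|K_{s,t}(x)\one_{\mathcal G}\|_m\le Cm^2r^{3/4}\bigl(\M(a,\lambda)^{1/2}+e^{-N}\bigr).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
By reversibility, the time reversal of $u$ modulo $\sL$ solves the same equation, with a white noise $\widehat W$ in its own filtration. Let $\chi$ be a smooth function satisfying the boundary conditions. Over any time interval, the increments of the two noises are
\begin{equation}\label{fb}
\Delta W(\chi)=\la\Delta u,\chi\ra-S,\qquad\Delta\widehat W(\chi)=-\la\Delta u,\chi\ra-S,
\end{equation}
where $S$ is the integral of $\frac12\la u,\chi''\ra+\la b(u),\chi\ra$ over the interval. Let $\theta$ be a cylinder function. Add the two identities, multiply by $\theta(u)$ at the right endpoint, and sum over a partition whose mesh tends to $0$. The covariation of $\theta(u)$ and $W(\chi)$ is $\int\la\nabla\theta(u),\chi\ra d\tau$, so
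$$
\int_s^t\la2\theta(u)b(u)+\nabla\theta(u),\chi\ra\,d\tau=-\int_s^t\theta(u)\la u,\chi''\ra\,d\tau-Y-\widehat Y .
$$
Here $Y$ and $\widehat Y$ are the It\^o integrals of $\theta(u)\chi$ against $W$ and $\widehat W$, each in its own direction of time. By approximation, $\chi$ may depend on time in a piecewise continuous way. Replacing $f$ by its Fej\'er sums and passing to the limit, we may also take
$$
\theta(f):=\tfrac12\bigl(1-e^{-2\U_I(f)}\bigr),\qquad\U_I(f):=\int_Ih'(f(z))\,dz,
$$
where $I$ is an interval containing the support of $\chi$. For this choice $2\theta(f)b(f)+\nabla\theta(f)=b(f)$ on $I$. Therefore
\begin{equation}\label{key}
\int_s^t\la b(u),\chi\ra\,d\tau=-\int_s^t\theta(u)\la u,\chi''\ra\,d\tau-Y-\widehat Y .
\end{equation}

Choose $\psi\in\C_c^\infty(-1,1)$ with $\sum_i\psi(\cdot-i)=1$. Then $p_{t-\tau}(x,\cdot)$ is the sum over $i\in\Z$ and $\ell=2^{-j}\sqrt{t-s}$, $j\ge0$, of the functions
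$$
\chi_\tau:=\one_{\{\ell^2/4<t-\tau\le\ell^2\}}\bigl(g_{t-\tau}(\cdot-x)\,\psi((\cdot-x)/\ell-i)\bigr)^\sharp .
$$
Each of them is supported in an interval $I\subset B(x,(|i|+1)\ell)$ of length at most $2\ell$, and $|\chi|+\ell^2|\chi''|\le Ce^{-|i|}\ell^{-1}$. Since $\int\chi''=0$, \eqref{transfer} gives $\|\la u,\chi''\ra\|_{2m}\le C\sqrt m\,e^{-|i|}\ell^{-3/2}$. Let $\Gamma\subset\R$ be closed and $\sL$-periodic. Using $|\theta|\le|\U_I|e^{2|\U_I|}$, \eqref{transfer}, Lemma~\ref{L:BM} and $m\le r^{-1/5}$, we get
$$
\|\theta(u_\tau)\one_{\{u_\tau(I)\subset\Gamma\}}\|_{2m}\le Cm\ell^{1/4}\|h\one_\Gamma\|_{L_2(0,\sL)} .
$$
On the event that $u\in\Gamma$ on $[s,t]\times I$, this indicator can be inserted into all three terms on the right of \eqref{key}, by locality of stochastic integrals. The Burkholder--Davis--Gundy inequality, whose constant is $C\sqrt m$, then bounds the $L_m$ norm of \eqref{key} on this event by
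$$
Cm^{3/2}e^{-|i|}\ell^{3/4}\|h\one_\Gamma\|_{L_2(0,\sL)} .
$$
Summing over $i$ and $\ell$ with $\Gamma=\R$ gives the first bound in (i). To get (iii), use instead $\Gamma=[a-\lambda,a+\lambda]+\sL\Z$ whenever $|i|+1\le N$.

The second bound in (i) follows from the mild formulation and $\|u_s(z)-u_s(y)\|_m\le C\sqrt{m|z-y|}$. The increments of $K_\tau=u_\tau-P_\tau u_0-V_\tau$ obey the same bound. The parabolic grid of mesh $2^{-j}r^2$ in $[0,r^2]\times D$ has at most $C8^jr^{-4}$ points. Hence chaining bounds the norm in (ii) by $Cm^2r^{-4/m}(r^{3/4}+r\sum_j8^{j/m}2^{-j/2})\le Cm^2r^{3/4}$.
\end{proof}

\subsection{Estimates for fixed initial conditions}

\begin{lemma}\label{L:mom}
For all $t\ge0$ and $m<\infty$, we have $\|u^f_t(x)-f(0)\|_m\le C_m(1+[f]+\sqrt t)$.
\end{lemma}

\begin{proof}
For a stationary solution $\bar u$, \eqref{fb} shows that $2\la\bar u_t-\bar u_0,1\ra$ is the difference of two centered Gaussian variables of variance $t$. Hence $\|\bar u_t(x)-\bar u_0(0)\|_m\le C_m(1+\sqrt t)$. Choose random integers $n_\pm$ such that $\bar u_0+n_-\sL\le f\le\bar u_0+n_+\sL$ and $\|\bar u_0+n_\pm\sL-f(0)\|_\infty\le[f]+[\bar u_0]+\sL$, and apply (F1).
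\end{proof}

In particular $\|K_t(x)\|_m\le C_m(1+[f])$ for $t\le1$. We use this without further mention to discard events of probability $O(r^\infty)$ in moment estimates.

\begin{lemma}\label{L:ball}
Let $M\ge1$, $[f]\le M$, $y\in D$, $\sigma\in[r^2,1]$ and $\Lambda:=MN^3$. The set
$$
\bigl\{f':\ 0\le f'(x)-f(x)\le C\Lambda\sqrt{\sigma(r+|x-y|)}\ \text{ for all }x\in D\bigr\},
$$
taken modulo $\sL$, has $\mu$-measure at least $\exp(-C\Lambda^2\sigma^{-1}|\log r|)$.
\end{lemma}

\begin{proof}
Put $\omega(x):=\sigma(r+|x-y|)\ge r^3$. Divide $D$ into $n\le C\sigma^{-1}|\log r|$ intervals, over each of which the integral of $1/\omega$ lies in $[1/4,1/2]$. On each interval $\omega$ is comparable to the length, so $f$ oscillates by at most $C\Lambda\sqrt\omega$. Require that $(f'-f)/\sqrt\omega\in[C_1\Lambda,C_1\Lambda+1/2]$ at all division points, and that $f'$ stays within $\sqrt\omega$ of its linear interpolation. If $C_1$ is large, such an $f'$ belongs to the set. The Gaussian density at the division points and the independence of the bridges between them show that this event has $\mu_0$-measure at least $r^2e^{-C\Lambda^2n}$. Finally, $\mu(\cdot)\ge c\mu_0(\cdot)^2$ by \eqref{rho}.
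\end{proof}

When we condition $\mu$ on this set, we always choose a representative which lies in it.

\begin{lemma}\label{L:rough}
Let $u=u^f$.
\begin{enumerate}
\item[\rm(i)] If $[f]\le r^{-\kappa}$, then w.o.p. $\sup_{t\le r^2}\|K_t\|_\infty\le r^{1/2+\kappa}$.
\item[\rm(ii)] If $[f]\le r^{-\kappa/2}$, then w.o.p., for all $s\le t\le r^2$,
$$
\|K_{s,t}\|_\infty\le(t-s)^{1/4},\qquad[K_t]\le1,\qquad[u_t]\le[f]+N .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $y$ and apply Lemma~\ref{L:ball} with $M=r^{-\kappa}$ and $\sigma=r^{8\kappa}$, so that $\Lambda\le r^{-2\kappa}$. Let $\bar u$ be a stationary solution with noise $W$, conditioned to start in the resulting set. The conditioning event has probability at least $\exp(-Cr^{-12\kappa}|\log r|)$. By Lemma~\ref{L:stat}(ii) with $m=r^{-13\kappa}$, the drift term of $\bar u$ satisfies $|\bar K|\le Cr^{3/4-26\kappa}$ on $[0,r^2]\times D$ w.o.p., even after conditioning. Since $u\le\bar u$, for $t\le r^2$ and $x\in B(y,r)$ we get
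$$
K_t(x)\le\bar K_t(x)+P_t(\bar u_0-f)(x)\le Cr^{3/4-26\kappa}+Cr^{1/2+2\kappa}\le r^{1/2+\kappa}.
$$
Cover $D$ by such balls. The lower bound follows by considering $-u$.

(ii) Let $\ell=2^{-j}r$, $j\ge0$, and $s_0\in(\ell^2/2)\Z\cap[0,r^2]$. By (i), the Markov property and a union bound, w.o.p. the following holds for all these pairs: if $[u_{s_0}]\le\ell^{-\kappa}$, then $\|K_{s_0,t}\|_\infty\le\ell^{1/2+\kappa}$ for $t\in[s_0,s_0+\ell^2]$. We work on this event and assume also that $[V_t]\le N/2$ for $t\le r^2$.

Since $b$ is bounded, $t\mapsto[K_t]$ is continuous. Let $t_*$ be the minimum of $r^2$ and the first time at which it equals $1$. For $t\le t_*$ we have $[u_t]\le[f]+N\le r^{-\kappa}$. Every $[s,t]\subset[0,t_*]$ lies in some $[s_0,s_0+\ell^2]$ with $\ell^2\le8(t-s)$, and $K_{s,t}=K_{s_0,t}-P_{t-s}K_{s_0,s}$. Hence $\|K_{s,t}\|_\infty\le C(t-s)^{1/4+\kappa/2}$. With $\tau_j=2^{-j}t$ we obtain
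$$
[K_t]\le\sum_{j\ge0}[P_{\tau_{j+1}}K_{t-\tau_j,t-\tau_{j+1}}]\le Cr^\kappa<1,\qquad t\le t_* .
$$
Thus $t_*=r^2$, and all three bounds follow.
\end{proof}

\section{Proofs of key propositions}\label{S:5}

\subsection{Proof of Proposition~\ref{P:Q}}

Fix $t>0$, $x,y\in D$ and $f$. Let $u=u^f$, let $\mathsf s$ be the standard deviation of $u_t(x)$, and put
$$
Q^*(d):=\sup\bigl\{Q_t^{f'}(x,z):\ [f']\le[f]+1,\ z\in B(y,3d)\bigr\}.
$$
For a bounded deterministic $\zeta$ on $[0,t]\times D$, we write $W(\zeta)$ for its Wiener integral and $|\zeta|_2$ for its $L_2$ norm. The next lemma says that if a change of the noise affects the linear equation only inside a box, then it has little effect on $u$ outside the box.

\begin{lemma}\label{L:refl}
Let $\ell\le\sqrt t$ be small, $\ell\le d\le1/6$ and $0<a\le\ell^{1/2+\kappa}$. Put $\chi:=(3-|\cdot-y|/d)_+\wedge1$. Assume that for each of the initial conditions $f$ and $f\pm4a\chi$ we have $|K|\le a$ on $[0,\ell^2]\times B(y,d)$ with probability $1-O(\ell^\infty)$.

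Assume that $\zeta_s(z)$ and $\Xi_s(z):=\int_0^sP_{s-\tau}\zeta_\tau(z)\,d\tau$ vanish for $|z-y|\ge d$. Assume further that either they vanish for $s\ge\ell^2$, or $t=\ell^2$ and $|x-y|>d$. Then
$$
|\E[u_t(x)W(\zeta)]|\le|\zeta|_2\bigl(C\ell^{-\eps}ad\,Q^*(d)+O(\ell^\infty)\,\mathsf s\bigr).
$$
\end{lemma}

\begin{proof}
Normalize $|\zeta|_2=1$ and put $\xi:=W(\zeta)$. The reflected noise $\dot W-2\xi\zeta$ is again a white noise. The reflection changes $\xi$ to $-\xi$ and $V$ to $V-2\xi\Xi$. If $u'$ is the solution started from $f$ with the reflected noise, then
$$
2\E[u_t(x)\xi]=\E[(u_t(x)-u'_t(x))\xi].
$$
Let $u^\pm$ be the solutions with noise $W$ started from $f\pm4a\chi$. Consider the event that $|\xi|\le\ell^{-\eps}$ and that the bound on $K$ holds for $u$, $u'$, $u^+$ and $u^-$. Its complement contributes $O(\ell^\infty)\mathsf s$.

On $[0,\ell^2]\times B(y,d)$ we have $P_s\chi\ge1/2$. So on our event $u^+_s\ge P_sf+V_s+a$ and $u_s^-\le P_sf+V_s-a$ in this box. Hence $u^-\le u'\le u^+$ at all points of the box where $\Xi=0$, in particular on its lateral boundary. The two noises agree outside $B(y,d)$, so by (F1) the ordering holds there up to time $\ell^2$. In the second case of the lemma this covers the point $(t,x)$. In the first case the ordering holds on all of $D$ at time $\ell^2$, and it persists afterwards.

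In both cases $|u_t(x)-u_t'(x)|\le u_t^+(x)-u_t^-(x)$. The right-hand side is nonnegative almost surely. Since $[4a\chi]\le4ad^{-1/2}\le1$, its mean is at most $Cad\,Q^*(d)$.
\end{proof}

Fix $\vartheta\in\C_c^\infty((-1,1)^2)$ equal to $1$ on $[-1/2,1/2]^2$, and define for $s\in[0,t]$
$$
\Xi_s^\ell:=\Bigl(\bigl(1-\vartheta(s/\ell^2,(\cdot-y)/\ell)\bigr)g_s(\cdot-y)\Bigr)^\sharp,\qquad\zeta^\ell:=\bigl(\partial_s-\tfrac12\partial^2_{zz}\bigr)\Xi^\ell .
$$
Then $\Xi_0^\ell=0$, and $\zeta^\ell$ is supported in $\{s<\ell^2,\ |z-y|<\ell\}$. For $\ell^2\le t$ it has integral $1$, bounded $L_1$ norm, and $|\zeta^\ell|_2\le C\ell^{-3/2}$. By Gaussian integration by parts and (F2),
$$
\E[u_t(x)W(\zeta^\ell)]=\int\!\!\int\zeta^\ell_s(z)\,\E J(s,z;t,x)\,dz\,ds\to Q_t^f(x,y)\quad\text{as }\ell\to0 .
$$
Let $\ell_0\le\sqrt t$ be small. Apply the first case of Lemma~\ref{L:refl} to $\zeta^{\ell/2}-\zeta^\ell$, with $d=\ell=2^{-j}\ell_0$ and $a=a_\ell$, and sum over $j\ge0$. This gives
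\begin{equation}\label{tele}
\bigl|Q^f_t(x,y)-\E[u_t(x)W(\zeta^{\ell_0})]\bigr|\le CQ^*(\ell_0)\sum_\ell\ell^{-1/2-\eps}a_\ell+O(\ell_0^\infty)\,\mathsf s ,
\end{equation}
provided that the numbers $a_\ell$ satisfy the hypothesis of the lemma. If $[f]+1\le\ell_0^{-\kappa}$, Lemma~\ref{L:rough}(i) allows $a_\ell=\ell^{1/2+\kappa}$, and the sum is then at most $C\ell_0^{\kappa-\eps}$. Note also that for $t=r^2$ we have $\Xi^r_t(x)=p_t(x,y)$, and so
\begin{equation}\label{top}
\bigl|\E[u_t(x)W(\zeta^r)]-p_t(x,y)\bigr|\le Cr^{-3/2}\|K_t(x)\|_2 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P:Q}]
Fix $t$ and put $M_f:=1+[f]$. The quantity $S:=\sup_{f,x,y}M_f^{-k}Q_t^f(x,y)$ is finite by (F2). Take $\ell_0:=\min(\sqrt t,c_1M_f^{-1/\kappa})$ with a small $c_1$. By \eqref{tele},
$$
Q_t^f(x,y)\le C\ell_0^{-3/2}\mathsf s+Cc_1^{\kappa/2}(2M_f)^kS .
$$
Fix $c_1$ so that the last term is at most $M_f^kS/2$. If $\ell_0=\sqrt t$, then $\mathsf s\le Ct^{1/4}$ by Lemma~\ref{L:rough}(i), and the first term is at most $Ct^{-1/2}$. Otherwise Lemma~\ref{L:mom} bounds it by $CM_f^{300}(M_f+\sqrt t)$. Hence $S\le C(t^{-1/2}+t^{1/2})+S/2$.
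\end{proof}

We will need two consequences of the same argument at short times.

\begin{lemma}\label{L:short}
Let $t=r^2$ and $[f]\le r^{-\kappa/(4k)}$. Then $|Q_t^f(x,y)-p_t(x,y)|\le r^{-1+\kappa/2}$ for all $x,y$, and $Q^f_t(x,y)=O(r^\infty)$ if $|x-y|\ge Nr$.
\end{lemma}

\begin{proof}
Proposition~\ref{P:Q} gives $Q^*(r)\le Cr^{-1-\kappa/4}$. The first claim follows from \eqref{tele}, \eqref{top} and Lemma~\ref{L:rough}(i).

Put $d:=N^{1/2}r$. For $s\le r^2$ the function $\zeta^d_s$ only involves $g_s$ and its derivative at arguments of size at least $d/2$. Hence $|\zeta^d|_2=O(r^\infty)$. If $|x-y|>d$, the second case of Lemma~\ref{L:refl} applies to $\zeta^r-\zeta^d$, with $\ell=r$ and $a=r^{1/2+\kappa}$. Together with \eqref{tele}, it gives
$$
Q_t^f(x,y)\le r^{\kappa/2}Q^*(d)+O(r^\infty)\qquad\text{if }|x-y|>d\text{ and }[f]+1\le r^{-\kappa}.
$$
Each use of this inequality moves $y$ by at most $3d$ and increases $[f]$ by at most $1$. If $|x-y|\ge Nr$, then for any fixed $n$ and small $r$ we can use it $n$ times and finish with Proposition~\ref{P:Q}. This yields $Q_t^f(x,y)\le C_nr^{n\kappa/2-2}$.
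\end{proof}

\begin{lemma}\label{L:local}
Let $[f]\le N$ and $s\le t\le r^2$. In every $L_m(\Omega)$, the variable $K_{s,t}(x)$ differs by $O(r^\infty)$ from its conditional expectation given the noise in $[0,t]\times B(x,4Nr)$.
\end{lemma}

\begin{proof}
We have $K_{s,t}=u_t-P_{t-s}u_s-V_{s,t}$, and the heat kernel has Gaussian tails. So it suffices to prove the claim for $u_t(x)$ and the ball $O:=B(x,2Nr)$.

Let $u'$ be the solution obtained by resampling the noise outside $O$. Put $\chi:=(2-\operatorname{dist}(\cdot,\partial O)/r)_+\wedge1$ and $a:=Nr^{1/2}$. Let $u^\pm$ start from $f\pm4a\chi$ with noise $W$; these functions have seminorm at most $5N$. W.o.p., $|V|+|K|\le a$ up to time $r^2$ for all four solutions. Then $u^-\le u'\le u^+$ on $\partial O$, and by (F1) also in $O$. By Lemma~\ref{L:short} at scale $\sqrt t$, $\E(u_t^+(x)-u_t^-(x))=O(r^\infty)$. Hence $u_t(x)-u'_t(x)=O(r^\infty)$ in $L_1$, and by interpolation in every $L_m$. It remains to take the conditional expectation given $W$.
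\end{proof}

\subsection{Proof of Proposition~\ref{P:tight}}

We first couple $u=u^f$ with a process which is locally comparable to a stationary one. Let $[f]\le2N$ and $y\in D$. Sample $v_0$, independently of $W$, from $\mu$ conditioned on the set of Lemma~\ref{L:ball} for the function $f+r^{1/2}$ and $\sigma=1$. Let $v$ solve \eqref{SPDE} on $[0,r^2]$ with noise $W$ and the additional force $-F$, where
\begin{equation}\label{force}
F_t:=Nr^{-2}\,\one_{B(y,N^2r)}\,\bigl((v_t-u_t)_+\wedge N^6r^{1/2}\bigr).
\end{equation}
Put $w:=v-u$, $\varphi:=\exp(-|\cdot-y|/(Nr))$ and $K^v_{s,t}:=\int_s^tP_{t-\tau}b(v_\tau)\,d\tau$. By (F1), $0\le w\le CN^4$ almost surely. Moreover,
\begin{equation}\label{w}
w_t=P_{t-s}w_s+K^v_{s,t}-K_{s,t}-\int_s^tP_{t-\tau}F_\tau\,d\tau .
\end{equation}

\begin{lemma}\label{L:couple}
The following statements hold.
\begin{enumerate}
\item[\rm(i)] A set of paths modulo $\sL$ which has probability at most $\exp(-N^{17})$ for the stationary solution has probability $O(r^\infty)$ for $v$.
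\item[\rm(ii)] W.o.p., $w\le N^6r^{1/2}$ on $[0,r^2]\times B(y,N^2r)$.
\item[\rm(iii)] $\E\|\varphi w_t\|_\infty=O(r^\infty)$, uniformly in $t\in[r^2/4,r^2]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditioning event has measure at least $\exp(-N^9)$, and $|F|_2^2\le2N^{16}$. By Girsanov's theorem and the Cauchy--Schwarz inequality, the probability in (i) is at most $\exp(\frac12(N^9-N^{17})+N^{16})$. This proves (i).

By (i) and Lemma~\ref{L:stat}(ii) with $m=N^{17}$, w.o.p. $|K^v_t|\le r^{1/2}$ for all $t\le r^2$. The same holds for $K$. Since $P_tw_0\le CN^5r^{1/2}$ on $B(y,N^2r)$, (ii) follows from \eqref{w}.

For each $s\le r^2$ we have $[v_s]\le N^9$ w.o.p. by (i), and $[u_s]\le3N$ w.o.p. by Lemma~\ref{L:rough}(ii). The weight $\varphi$ changes by a factor of at most $e$ over distance $Nr$. Hence Lemma~\ref{L:short} at scale $\sqrt\tau$ gives
\begin{equation}\label{twosided}
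c\varphi(z)\le\int\varphi(x)Q_\tau^{f'}(x,z)\,dx\le C\varphi(z)+O(r^\infty),\qquad\tau\le r^2,\ [f']\le N^9 .
\end{equation}
Put $\Psi_\tau(f'):=\E\la u_\tau^{f'},\varphi\ra$ and $z(t):=\E\la w_t,\varphi\ra$. Switch the force off at time $\tau\in[s,t]$ and differentiate the resulting solution at time $t$ with respect to $\tau$. By (F2) and the Markov property,
$$
z(t)=\E\bigl[\Psi_{t-s}(v_s)-\Psi_{t-s}(u_s)\bigr]-\E\int_s^t\!\!\int_{D^2}\varphi(x)Q^{v_\tau}_{t-\tau}(x,x')F_\tau(x')\,dx\,dx'\,d\tau .
$$
The first bracket always lies in $[0,CN^4]$, and the last integrand is nonnegative. So we may discard the exceptional events and use \eqref{twosided}. By (ii) the truncation in \eqref{force} is w.o.p. inactive, and $\varphi\le e^{-N}$ outside $B(y,N^2r)$. Therefore
$$
z(t)+cNr^{-2}\int_s^tz(\tau)\,d\tau\le Cz(s)+O(r^\infty),\qquad s\le t\le r^2 .
$$
In particular $z(t)\le Cz(\tau)+O(r^\infty)$ for $\tau\le t$. Inserting this into the integral, we get $z(t)\le CnN^{-1}z(s)+O(r^\infty)$ when $t-s=r^2/(4n)$. After $n$ iterations, $z(t)\le C_nN^{4-n}$ for $t\ge r^2/4$. Thus $z(t)=O(r^\infty)$. Now (iii) follows from the inequality $\|g\|_\infty\le C(\|g\|_{L_1}+\|g\|_{L_1}^{1/4}[g]^{3/4})$, since $[\varphi w_t]\le r^{-1}$ w.o.p.
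\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:tight}]
If $u_0$ has law $\mu_0$, tightness follows from Lemma~\ref{L:stat}(i), \eqref{rho} and Kolmogorov's criterion.

Let $u_0=f\in\C^{1/2-}$, and let $r$ be so small that $[f]\le N$. Sample $\widetilde v_0$ from $\mu$ conditioned on the set of Lemma~\ref{L:ball} for $f$ and $\sigma=r^2$. Then $f\le\widetilde v_0\le f+r^{1/2}$. Up to time $r^2$, let $\widetilde v$ evolve like $v$, but with the indicator removed from \eqref{force}. Afterwards let it evolve with no force. As in Lemma~\ref{L:couple}(i), sets of stationary probability at most $\exp(-r^{-3})$ have probability $O(r^\infty)$ for $\widetilde v$.

By (F1), $u\le\widetilde v\le v$ on $[0,r^2]$ for every choice of $y$. Covering $D$ by balls of radius $Nr$ and using Lemma~\ref{L:couple}(iii), we get $\E\|\widetilde v_{r^2}-u_{r^2}\|_\infty=O(r^\infty)$. After time $r^2$, the process $\widetilde v$ lies below the solution restarted from $u_{r^2}+\|\widetilde v_{r^2}-u_{r^2}\|_\infty$. We have $0\le\widetilde v-u\le\sL$, and $[u_{r^2}]\le2N$ w.o.p. So Proposition~\ref{P:Q} yields
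$$
\E|\widetilde v_t(x)-u_t(x)|=O(r^\infty),\qquad t\in[2r^2,T].
$$

Let $\Delta:=|t-s|^{1/2}+|x-x'|$ be small and take $r:=\Delta^{1/24}$. If $s,t\ge2r^2$, we apply Lemma~\ref{L:stat}(i) at scale $\Delta$ with $m=r^{-3}=\Delta^{-1/8}$. It gives $|\widetilde v_t(x)-\widetilde v_s(x')|\le C\Delta^{1/4}$ w.o.p., and hence the same bound for $u$. Otherwise $s,t\le4r^2$, and this bound for $u$ follows from Lemma~\ref{L:rough}(ii) at scale $2r$. Thus $\|u_t(x)-u_s(x')\|_m\le C_{m,f,T}\Delta^{1/4}$ for every $m$, and Kolmogorov's criterion applies.
\end{proof}

\subsection{Proof of Proposition~\ref{P:noise}}

The coupling allows us to replace the crude exponent $\kappa$ by the local size of $h$. Define
$$
\eta_{r,A}(a):=N^Ar^{1/4}\M(a,N^Ar^{1/2})^{1/2},\qquad a\in\R .
$$
The exponent $A$ will be at most $k+42$. For $\eps$ small we then have
\begin{gather}
r^{1/2}\le\eta_{r,A}\le CN^Ar^{1/4}\le r^{1/5},\qquad\int_0^{\sL}\eta_{r,A}(a)^2\,da\le CN^{3A}r,\label{eta1}\\
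\eta_{\ell,A}(a')\le(\ell/r)^{1/5}\eta_{r,A+1}(a)\qquad\text{if }\ell\le r\text{ and }|a-a'|\le N^Ar^{1/2}.\label{eta2}
\end{gather}
The integral bound in \eqref{eta1} is Fubini's theorem. Note that if $[f]\le2N$, then $f$ oscillates by at most $N^3r^{1/2}$ on balls of radius $2Nr$.

\begin{lemma}\label{L:sharp}
Denote by $K^f$ the drift term of $u^f$.
\begin{enumerate}
\item[\rm(i)] If $[f]\le2N$, then w.o.p. $|K^f_t(x)|\le r^{1/2}\eta_{r,37}(f(x))$ for all $t\le r^2$ and $x\in D$.
\item[\rm(ii)] If $[f],[f']\le N$ and $t=r^2$, then with $\eta:=\eta_{r,k+42}$,
$$
|\E K_t^f(x)-\E K_t^{f'}(x)|\le\|f-f'\|_\infty\bigl(\eta(f(x))+\eta(f'(x))\bigr).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Fix $y$ and take $s=r^2/4$, $t=r^2$ in \eqref{w}. We have $P_\tau(1/\varphi)(y)\le C$ for $\tau\le r^2$, and $F\le Nr^{-2}w$. So Lemma~\ref{L:couple}(iii) gives $\E|K^f_{s,t}(y)-K^v_{s,t}(y)|=O(r^\infty)$. By Lemma~\ref{L:couple}(ii) and Lemma~\ref{L:rough}(i), w.o.p. $|v-f(y)|\le N^7r^{1/2}$ on $[0,r^2]\times B(y,Nr)$. Apply Lemma~\ref{L:stat}(iii) with $m=N^{17}$, and transfer the resulting tail bound to $v$ by Lemma~\ref{L:couple}(i). We obtain, for every fixed $m$,
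\begin{equation}\label{onestep}
\|K^f_{r^2/4,r^2}(y)\|_m\le C_mr^{1/2}\eta_{r,34}(f(y)).
\end{equation}

For $t\le r^2$ write $K^f_t=\sum_{j\ge0}P_{t-t_j}K^f_{t_{j+1},t_j}$, where $t_j=4^{-j}t$. We use \eqref{onestep} at the scales $\sqrt{t_j}$, Minkowski's inequality and \eqref{eta2}. This gives $\|K^f_t(x)\|_m\le C_mr^{1/2}\eta_{r,35}(f(x))$. Since $m$ is arbitrary, w.o.p. $|K_t^f(x)|\le r^{1/2}\eta_{r,36}(f(x))$ at all points of a parabolic grid of mesh $r^4$. By Lemma~\ref{L:rough}(ii), w.o.p. $K^f$ oscillates by at most $r$ on each cell of the grid. This proves (i).

(ii) Let $|x-y|\le Nr$. By (i) at scale $\ell\le r$ and \eqref{eta2}, the numbers
$$
a_\ell:=\ell^{1/2}(\ell/r)^{1/5}\eta_{r,38}(f(x))\le\ell^{7/10}
$$
satisfy the hypothesis of Lemma~\ref{L:refl} with $d=\ell$. Insert them into \eqref{tele} with $\ell_0=r$. We have $Q^*(r)\le CN^kr^{-1}$ by Proposition~\ref{P:Q}, and we bound \eqref{top} by (i). Thus
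$$
|Q_t^f(x,y)-p_t(x,y)|\le CN^{k+1}r^{-1}\eta_{r,38}(f(x)).
$$
For $|x-y|\ge Nr$ both kernels are $O(r^\infty)$ by Lemma~\ref{L:short}. Hence
$$
\int|Q_t^f(x,y)-p_t(x,y)|\,dy\le\eta_{r,k+41}(f(x)).
$$
The kernel $Q^f_t-p_t$ is the derivative of $f\mapsto\E K_t^f$. If $\|f-f'\|_\infty\le r^{1/2}$, we integrate along the segment from $f$ to $f'$ and use \eqref{eta2}. Otherwise we bound the two expectations separately by (i).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:noise}]
By Lemma~\ref{L:mom} we may assume that $\delta$ is small. Let $(\F_s)$ be generated by $u_0$, $W$ and $\widetilde W$, and write $\E^s=\E[\,\cdot\,|\F_s]$. Put $w:=u-v$ and $Z_{s,t}:=K^u_{s,t}-K^v_{s,t}$. We write $Y\prec a$ if $\|Y\|_m\le C_{m,\gamma}\delta^{-\gamma}a$ for all $m<\infty$ and $\gamma>0$, uniformly in the time and space variables.

\emph{Step 1. A self-improving bound.} Suppose that $a\in[\delta,1]$ and $\|w_s\|_\infty\prec a$ for $s\le\delta^{1/2}$. We claim that
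\begin{equation}\label{improve}
Z_{0,\tau}(x)\prec\delta+a\delta^{1/16},\qquad\tau\le\delta^{1/2}.
\end{equation}
For $\tau\le\delta^4$ this follows from Lemma~\ref{L:stat}(i). Otherwise choose $n$ with $2^{-n}\tau\in[\delta^4,2\delta^4)$, and let $\Pi_j$ be the partition of $[0,\tau]$ into $2^j$ equal intervals. For $[s,t]\in\Pi_j$ define
$$
s':=\frac{s+t}2,\quad Y_{s,t}:=\E^{s'}Z_{s',t}\quad\text{if }j<n;\qquad s':=s,\quad Y_{s,t}:=Z_{s,t}\quad\text{if }j=n .
$$
We have $Z_{s,t}=P_{t-s'}Z_{s,s'}+Z_{s',t}$. Also $\E^0Z_{0,\tau}=0$, because $u$ and $v$ have the same law given $\F_0$. Telescoping the sums $\sum_{\Pi_j}P_{\tau-t}\E^sZ_{s,t}$ in $j$, we find
\begin{equation}\label{sew}
Z_{0,\tau}(x)=\sum_{j=0}^n\sum_{[s,t]\in\Pi_j}\xi_{s,t},\qquad\xi_{s,t}:=P_{\tau-t}(Y_{s,t}-\E^sY_{s,t})(x).
\end{equation}
For each $j$ the inner sum consists of martingale differences.

Fix $[s,t]$ and put $r:=\sqrt{t-s'}\in[\delta^2,\delta^{1/4}]$, $A:=k+42$ and $\eta:=\eta_{r,A}$. By stationarity, the seminorms of $u$ and $v$ at the times $s$ and $s'$ are w.o.p. at most $N/2$. We use the Markov property at time $s'$, with Lemma~\ref{L:sharp}(ii) if $j<n$ and Lemma~\ref{L:sharp}(i) if $j=n$. It follows that w.o.p.
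\begin{equation}\label{Y}
|Y_{s,t}(y)|\le(\|w_{s'}\|_\infty+2\delta)\bigl(\eta(u_{s'}(y))+\eta(v_{s'}(y))\bigr),\qquad y\in D .
\end{equation}
For $t=\tau$, this and \eqref{eta1} give $\|\xi_{s,t}\|_m\le C_{m,\gamma}\delta^{-\gamma}N^Aa\tau^{1/8}$.

Let $\sigma:=\tau-t>0$. Divide $D$ into intervals $I_i$ with lengths between $17Nr$ and $34Nr$, and put $X_i:=\int_{I_i}p_\sigma(x,y)Y_{s,t}(y)\,dy$. Apply Lemma~\ref{L:local} at scale $2r$, starting from time $s$. Up to an error $O(\delta^\infty)$ in $L_m$, the variable $X_i$ is determined by $\F_s$ and by the restriction of $(W,\widetilde W)$ to $[s,t]$ times the $8Nr$-neighborhood of $I_i$; the conditional expectation $\E^{s'}$ preserves this property. So, up to such errors, the $X_i$ split into three families, each of which is independent given $\F_s$. Conditional symmetrization, Khintchine's inequality and the Cauchy--Schwarz inequality yield, for $m\ge2$,
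$$
\|\xi_{s,t}\|_m^2\le C_m\Bigl\|\sum_iX_i^2\Bigr\|_{m/2}+O(\delta^\infty)\le C_mNr\Bigl\|\int p_\sigma(x,y)^2Y_{s,t}(y)^2\,dy\Bigr\|_{m/2}+O(\delta^\infty).
$$
Next cut $D$ into intervals of length about $\sqrt\sigma$. On each of them we use \eqref{transfer}, Lemma~\ref{L:BM}(i) and the integral bound in \eqref{eta1}. Summing with the Gaussian weights, we get
$$
\Bigl\|\int p_\sigma(x,y)^2\eta(u_{s'}(y))^2\,dy\Bigr\|_m\le C_m\sigma^{-1}\sigma^{1/4}N^{3A}r,
$$
and the same for $v$. Combining this with \eqref{Y} by H\"older's inequality, we arrive at
$$
\|\xi_{s,t}\|_m^2\le C_{m,\gamma}\,\delta^{-2\gamma}N^{3A+1}a^2\,(t-s)(\tau-t)^{-3/4}.
$$
By the Burkholder--Davis--Gundy inequality, each inner sum in \eqref{sew} has $L_m$ norm at most $C_{m,\gamma}\delta^{-\gamma}N^{2A}a\tau^{1/8}$. There are at most $C|\log\delta|$ such sums, $N\le\delta^{-2\eps}$, and $\eps$ can be taken arbitrarily small. This proves \eqref{improve}.

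\emph{Step 2. Short times.} We have $w_\tau=(V_\tau-V'_\tau)+Z_{0,\tau}$, where $V'$ is the stochastic convolution of $W'$, and $V_\tau(x)-V_\tau'(x)\prec\delta$. So $w_\tau(x)$ satisfies the bound \eqref{improve}. Since $[w_\tau]\prec1$ by stationarity, taking the maximum over a grid of mesh $\delta^3$ gives $\|w_\tau\|_\infty\prec\delta+a\delta^{1/16}$. The hypothesis of Step 1 holds with $a=1$ by Lemma~\ref{L:mom}. After sixteen iterations,
\begin{equation}\label{shorttime}
\|w_\tau\|_\infty\prec\delta,\qquad\tau\le\delta^{1/2}.
\end{equation}

\emph{Step 3. Accumulation of errors.} Fix $t>0$, and put $n:=\lceil t\delta^{-1/2}\rceil$ and $t_i:=it/n$. Let $u^{(i)}$ be the stationary solution started from $u_0$ and driven by $W'$ up to time $t_i$ and by $W$ afterwards. Then $u^{(0)}_t=u_t$ and $u^{(n)}_t=v_t$. The solutions $u^{(i-1)}$ and $u^{(i)}$ agree at time $t_{i-1}$. By \eqref{shorttime},
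$$
a_i:=\|u^{(i)}_{t_i}-u^{(i-1)}_{t_i}\|_\infty\prec\delta .
$$
After time $t_i$ they have the same noise, and both lie between the solutions restarted from $u_{t_i}^{(i)}\pm a_i$. For $i<n$, Proposition~\ref{P:Q} gives
$$
\E|u_t^{(i)}(x)-u_t^{(i-1)}(x)|\le C\,\E\bigl[a_i(1+[u_{t_i}^{(i)}])^k\bigr]\bigl((t-t_i)^{-1/2}+t^{1/2}\bigr).
$$
Summing over $i$ and adding $\E a_n$, we conclude that $\E|u_t(x)-v_t(x)|\le C_tn\delta^{5/6}\le C_t\delta^{1/3}$.
\end{proof}

\appendix
\section{Estimates for Brownian motion}

For a function $g$ on $\R$ put $\|g\|_{\ul}:=\sup_a\|g\|_{L_2(a,a+1)}$. If $g$ has period $\sL\ge1$, then $\|g\|_{\ul}\le\|g\|_{L_2(0,\sL)}$.

\begin{lemma}\label{L:BM}
Let $X$ be a Brownian motion with any starting point, $\ell\le1$ and $m\ge1$. Let $h\in\C^1(\R)$ with $\|h\|_{\ul}\le R$, and put $U:=\int_0^\ell h'(X_s)\,ds$.
\begin{enumerate}
\item[\rm(i)] $\|\int_0^\ell g(X_s)^2\,ds\|_m\le Cm\ell^{1/2}\|g\|_{\ul}^2$ for every measurable $g$.
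\item[\rm(ii)] $\|U\one_{\{X([0,\ell])\subset\Gamma\}}\|_m\le Cm\ell^{1/4}\|h\one_\Gamma\|_{\ul}$ for every closed set $\Gamma\subset\R$.
\item[\rm(iii)] $\E e^{m|U|}\le2$ if $m\le c\ell^{-1/4}$, and $\E e^{m|U|}\le C_m$ for every $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $s\le1$ we have $\E g(X_s)^2\le Cs^{-1/2}\|g\|_{\ul}^2$, uniformly in the starting point. By the Markov property, the $n$th moment of the integral in (i) is at most $n!\,(C\ell^{1/2}\|g\|_{\ul}^2)^n$. This proves (i).

By It\^o's formula,
$$
U=2\int_{X_0}^{X_\ell}h(a)\,da-2\int_0^\ell h(X_s)\,dX_s .
$$
On the event in (ii) we may replace $h$ by $h\one_\Gamma$ in both terms. The first term is then at most $C\|h\one_\Gamma\|_{\ul}(|X_\ell-X_0|^{1/2}+|X_\ell-X_0|)$. The second is bounded by the Burkholder--Davis--Gundy inequality and (i). This proves (ii).

The first claim in (iii) follows from (ii) with $\Gamma=\R$ by expanding the exponential. For the second, divide $[0,\ell]$ into intervals of length at most $(c/m)^4$ and use the Markov property.
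\end{proof}

\end{document}
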